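\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}\newcommand{\y}{\mathbf{y}}\newcommand{\h}{\mathbf{h}}
\newcommand{\uu}{\mathbf{u}}\newcommand{\vv}{\mathbf{v}}\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}\newcommand{\ba}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ua}{\underline{a}}\newcommand{\ub}{\underline{b}}
\newcommand{\ual}{\underline{\alpha}}\newcommand{\ube}{\underline{\beta}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
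\newcommand{\cN}{\mathcal{N}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Simultaneous Prime Values of\\ Pairs of Quadratic Forms in Four Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two irreducible integral quadratic forms which together depend on 4 or more variables are simultaneously prime infinitely often, unless there is a local obstruction. No smoothness hypothesis is needed, so that a conjecture of Heath-Brown and Pierce is reduced to binary and ternary forms. For two quaternary forms of nonzero determinant we obtain the Bateman--Horn asymptotic formula. The proof combines an averaging over rational reflections with a two-dimensional Kloosterman refinement for factorable moduli.
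\end{abstract}

\tableofcontents

\section{Introduction}
Let $Q_1,Q_2\in\Z[x_1,\ldots,x_k]$ be distinct irreducible quadratic forms. Schinzel's Hypothesis predicts that they are simultaneously prime infinitely often as soon as the following holds.

\begin{condition}\label{local}
There is a real point at which $Q_1$ and $Q_2$ are both positive, and for each prime $p$ there is an integer point at which $p\nmid Q_1Q_2$.
\end{condition}

Heath-Brown and Pierce \cite{HBP} proved this when $k\ge5$ and the variety $Q_1=Q_2=0$ is nonsingular, and conjectured that irreducibility should be enough. Their route was to show that almost all locally representable pairs of integers are values of $(Q_1,Q_2)$. They also showed that this stronger assertion is false for $k=4$. Indeed, the proportion of such pairs represented by two quaternary forms can be arbitrarily small.

Their method was extended to three forms by Pierce, Schindler and Wood \cite{PSW}. Asymptotic formulae for the zeros of a nonsingular pair are now known in 10 variables, by Li, Rydin Myerson and Vishe \cite{LRV}, and in 9 variables, by Kim and Yeon \cite{KY}. Prime values of general systems in many variables were treated by Destagnol and Sofos \cite{DS}. There are also results in which one binary quadratic form is accompanied by linear forms, due to Fouvry and Iwaniec \cite{FI}, Green and Sawhney \cite{GS}, and Achenjang and Woo \cite{AW}. None of these covers a general pair of quaternary forms.

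Let $k_0$ be the least number of variables in which $Q_1$ and $Q_2$ can both be written after a linear substitution. Our first result proves the conjecture whenever $k_0\ge4$.

\begin{thm}\label{T1}
Let $Q_1,Q_2$ be distinct integral quadratic forms, irreducible over $\Q$ and satisfying Condition \ref{local}. Suppose that $k_0\ge4$, or that $k_0=3$ and the forms have different ranks. Then there are integer points at which $Q_1$ and $Q_2$ are both prime and both arbitrarily large.
\end{thm}

We do not treat the remaining cases, namely $k_0=2$, and $k_0=3$ with equal ranks. The central case of Theorem \ref{T1} is that of two quaternary forms, and here we have an asymptotic formula. Let $w:\R^4\to\R$ be a fixed non-negative smooth weight of compact support.

\begin{thm}\label{T2}
Let $Q_1,Q_2$ be non-proportional integral quaternary forms of nonzero determinant, both positive on the support of $w$. Then for any fixed $A>0$ we have
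\[\sum_{\x\in\Z^4}w(\x/B)\Lambda(Q_1(\x))\Lambda(Q_2(\x))=\mathfrak{S}B^4\int_{\R^4}w+O(B^4(\log B)^{-A}),\]
where
\[\mathfrak{S}=\prod_p\Big(1-\frac1p\Big)^{-2}\frac{\#\{\x\in\F_p^4:Q_1(\x)Q_2(\x)\ne0\}}{p^4}.\]
The product converges absolutely, and is positive under Condition \ref{local}.
\end{thm}

The primes enter only through their exponential sums. Put $N=B^2$, and for a finitely supported $g:\Z\to\C$ write
\[\hat g(\alpha)=\sum_ng(n)e(-\alpha n),\qquad \Delta(g)=N^{-1}\sup_\alpha|\hat g(\alpha)|.\]
Our main analytic result is as follows.

\begin{thm}\label{T3}
There is an absolute constant $c>0$ with the following property. Let $Q_1,Q_2$ be non-proportional integral quaternary forms of nonzero determinant. Let $f,g:\Z\to\C$ be bounded by $1$, with $g$ supported in $[-C_0N,C_0N]$. Then
\begin{equation}\label{Sdef}
S:=\sum_{\x\in\Z^4}w(\x/B)f(Q_1(\x))g(Q_2(\x))\ll_{Q_1,Q_2,w,C_0}B^4(\Delta(g)+B^{-1})^c.
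\end{equation}
\end{thm}

Thus, although the represented pairs may omit most of the plane, they are well distributed with respect to product sets. For example, Davenport's estimate for exponential sums with the Liouville function $\lambda$ gives
\[\sum_{\x\in\Z^4}w(\x/B)\lambda\big(Q_1(\x)Q_2(\x)\big)\ll_AB^4(\log B)^{-A},\]
where $\lambda(-n)=\lambda(n)$ and $\lambda(0)=0$. This is Chowla's conjecture for the product $Q_1Q_2$.

\subsection{Method of proof}
The sum $S$ is the integral of $\hat f(\alpha_1)\hat g(\alpha_2)$ against the generating function of the pair $Q_1,Q_2$. To apply Cauchy's inequality as in \cite{HBP}, one would want the mean square of this generating function over the minor arcs to be $o(B^4)$. In four variables the diagonal solutions already have order $B^4$, and so we must first change the problem.

The factor $f(Q_1(\x))$ is invariant under the rational reflections $\sigma_\uu$ of $Q_1$. We average over those with $|\uu|\asymp U$, and remove $f$ by Cauchy's inequality. This step is modelled on the argument of Daboussi and K\'atai \cite{Kat} for multiplicative functions. It replaces our pair by about $U^8$ pairs $(Q_2\circ\sigma_\uu,Q_2\circ\sigma_\vv)$, each defined on a lattice of index about $U^4$. With one exception, which we treat separately, almost all the new pencils have an irreducible determinant form, however singular the original pencil may be. Their normalized generating functions $\theta_\kappa$ have mean square about $U^4B^4$. We show that they are nearly orthogonal, so that their \emph{average} has mean square $o(B^4)$.

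The orthogonality is a statement about two quadratic forms in eight variables. We prove it by the two-dimensional Kloosterman refinement, with the appeal to positivity and homogeneity introduced in \cite{HBP}. Even with square-root cancellation in the complete sums this gives only $B^4$. We therefore use overlapping arcs in the manner of Jutila \cite{Jut}, with moduli which factor as $\ell r$, a device due to Munshi \cite{Mun}. The sum over $r$ then yields a power saving. Our arcs miss a small set, and we show by the geometry of numbers that this set is harmless. Related moment bounds, in more variables, appear in \cite{KY}.

\subsection{Notation}
Following \cite{HBP}, we underline vectors with two coordinates, and print the arguments of quadratic forms in bold. We write $Q_j(\x)=\frac12\x^TA_j\x$ with $A_j$ integral and symmetric. Also $e(t)=\exp(2\pi it)$, $e_q(t)=e(t/q)$, and $\E$ denotes an average over a finite set. Implied constants may depend on $Q_1,Q_2,w,C_0,A$ and $\ep$.

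The parameter $U$ will be large and will satisfy $U\le B^{c_0}$. The letter $H$ stands for a quantity $O(U^C)$, with $C$ absolute, which may change from one occurrence to the next. We take $c_0>0$ so small that $H\le B^{1/1000}$ at every occurrence.

\section{Preliminary estimates}
\subsection{Weyl's inequality}
For $\alpha\in\R/\Z$ choose a reduced fraction $a/q$ with $q\le B$ and $|q\alpha-a|\le1/B$, and set $\omega(\alpha)=q+N|q\alpha-a|$. One has the standard estimate
\begin{equation}\label{lin}
\sum_{|m|\ll B}(1+B\|\alpha m\|)^{-2}\ll B/\omega(\alpha).
\end{equation}
Let $Q$ be a fixed integral form in $j$ variables of nonzero determinant, and $W$ a smooth weight with bounded support and derivatives. Squaring and applying Poisson summation, one deduces from (\ref{lin}) that
\begin{equation}\label{weyl}
\sum_{\x\in\Z^j}W(\x/B)e(\alpha Q(\x)+\y\cdot\x)\ll B^j\omega(\alpha)^{-j/2}
\end{equation}
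uniformly for $\y\in\R^j$. For fixed $\sigma>1$ we have
\begin{equation}\label{mom}
\int_0^1\omega(\alpha)^{-\sigma}d\alpha\ll N^{-1}\sum_{q\le B}q^{1-\sigma}.
\end{equation}
In particular $Q$ takes any one value $O(B^2\log B)$ times for $|\x|\ll B$ if $j=4$, and $O(B^{3/2})$ times if $j=3$. Proper prime powers will therefore always be negligible.

\subsection{A model for the primes}
Let $z=\exp((\log N)^{1/10})$ and $P=\prod_{p<z}p$. We use Cram\'er's model
\[\Lambda^\sharp(n)=\frac{P}{\phi(P)}\mathbf{1}_{n\ge1,\ (n,P)=1}\ll\log N.\]
The fundamental lemma of the sieve \cite[Chapter 6]{IK} supplies upper and lower bound weights $\lambda_d^\pm$, bounded by $1$ and supported on $d\mid P$ with $d\le D=\exp((\log N)^{1/2})$, such that
\begin{equation}\label{FL}
\sum_d\lambda_d^\pm\gamma(d)=\big\{1+O\big(e^{-(\log N)^{2/5}}\big)\big\}\prod_{p<z}(1-\gamma(p)).
\end{equation}
This holds for multiplicative $\gamma$ with $0\le\gamma(p)\le2/p+O(p^{-2})$ and $1-\gamma(p)\gg1$. The next lemma is well known.

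\begin{lemma}\label{model}
The restriction $g$ of $\Lambda-\Lambda^\sharp$ to $[1,C_0N]$ has $\Delta(g)\ll(\log N)^{-A}$ for every fixed $A$.
\end{lemma}

For the proof let $T$ be a large power of $\log N$, and choose a reduced fraction with $q\le N/T$ and $|\alpha-a/q|\le T/(qN)$. Suppose that $q\le T$. By the Siegel--Walfisz theorem and (\ref{FL}), the functions $\Lambda$ and $\Lambda^\sharp$ have the same sum over any arithmetic progression modulo $q$ in $[1,C_0N]$, up to an error $O(NT^{-5})$. Partial summation then suffices. If $q>T$ we use Vinogradov's estimate for $\Lambda$. By (\ref{FL}) we may replace $\Lambda^\sharp(n)$ by $P\phi(P)^{-1}\sum_{d\mid n}\lambda_d^+$, whose exponential sum is $O((N/q+D+q)\log^2N)$. The lemma follows.

We note one consequence. Let $Q$ be a primitive quaternary form of nonzero determinant, positive on a closed ball $\Omega$. By Lemma \ref{model}, (\ref{weyl}) and (\ref{mom}), replacing $\Lambda$ by $\Lambda^\sharp$ in a smoothly weighted sum of $\Lambda(Q(\x))$ over $B\Omega$ costs $O(B^4(\log B)^{-A})$. The sum with $\Lambda^\sharp$ is $\gg B^4$ by (\ref{FL}). Hence
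\begin{equation}\label{one}
\#\{\x\in\Z^4\cap B\Omega:Q(\x)\text{ prime}\}\gg B^4/\log B
\end{equation}
for large $B$.

\section{Geometric conditions}\label{geom}
In Sections \ref{geom}--\ref{kloos} the forms are as in Theorem \ref{T3}. We suppose in addition that $Q_1$ is primitive and takes positive values, and that the following holds.

\begin{condition}\label{rk}
We have $\rank(A_2-\lambda A_1)\ge2$ for every $\lambda\in\C$.
\end{condition}

\subsection{The generic reflected pencil}
When $Q_1(\uu)\ne0$ the reflection
\[\sigma_\uu\x=\x-\frac{\x^TA_1\uu}{Q_1(\uu)}\uu\]
is an involution preserving $Q_1$. Put $A_\uu=\sigma_\uu^TA_2\sigma_\uu$, and define the determinant form
\[F_{\uu,\vv}(s,t)=\frac{\det(sA_\uu+tA_\vv)}{\det A_2}=s^4+\tau(\uu,\vv)s^3t+\cdots+t^4.\]

\begin{lemma}\label{generic}
We have $\tau=\tau_0/(Q_1(\uu)^2Q_1(\vv)^2\det A_2)$, where $\tau_0\in\Z[\uu,\vv]$ is coprime to $Q_1(\uu)Q_1(\vv)$. Moreover $F_{\uu,\vv}(s,1)$ is irreducible over $\Q(\uu,\vv)$.
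\end{lemma}

Write $S_\uu=Q_1(\uu)\sigma_\uu$. Since $\tau=\tr(A_\uu^{-1}A_\vv)$ we have
\[\tau_0=\tr\big(S_\uu\adj(A_2)S_\uu^TS_\vv^TA_2S_\vv\big).\]
Modulo $Q_1(\uu)$ we have $S_\uu\equiv-\uu\uu^TA_1$, and similarly for $\vv$. Thus
\begin{align*}
\tau_0&\equiv(\uu^TA_1\adj(A_2)A_1\uu)(\uu^TS_\vv^TA_2S_\vv\uu)\pmod{Q_1(\uu)},\\
\tau_0&\equiv(\vv^TA_2\vv)(\vv^TA_1S_\uu\adj(A_2)S_\uu^TA_1\vv)\pmod{Q_1(\vv)}.
\end{align*}
None of $A_2,A_\uu,A_\vv$ is proportional to $A_1$, so that no factor on the right is divisible by the corresponding irreducible modulus. This proves the first claim.

For the second, suppose that $F_{\uu,\vv}(s,1)=F_1F_2$ with monic factors of positive degree. Their coefficients lie in the integrally closed ring $\Q[\uu,\vv,1/Q_1(\uu)Q_1(\vv)]$. Let $e_i\ge0$ be the largest order of a pole along $Q_1(\vv)=0$ among the coefficients of $F_i$. Since $\sigma_\vv$ differs from the identity by a matrix of rank one, its exterior powers have at most simple poles. The coefficients of $F_{\uu,\vv}$ therefore have at most double poles, and $\tau$ has a double pole. By Gauss's lemma $e_1+e_2=2$. As $\tau$ is the sum of a coefficient of $F_1$ and one of $F_2$, we may assume that $e_2=2$ and $e_1=0$.

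The coefficients of $F_1$ are now polynomials in $\vv$. They take finitely many values along a generic line through the origin, because $F_{\uu,\vv}$ is unchanged on scaling $\vv$. Hence they are independent of $\vv$. Setting $\vv=\uu$ we see that $F_1$ divides $(s+1)^4$, whence $\det(A_\uu-A_\vv)$ vanishes identically.

On the other hand $Q_2(\sigma_\uu\x)=Q_2(\x)-l_\uu(\x)m_\uu(\x)$, where
\[l_\uu(\x)=\x^TA_1\uu/Q_1(\uu),\qquad m_\uu(\x)=\x^TA_2\uu-Q_2(\uu)l_\uu(\x).\]
The form $l_\uu m_\uu-l_\vv m_\vv$ has rank 4 if its four linear forms are independent. With $M=A_1^{-1}A_2$ it follows that $\uu,M\uu,\vv,M\vv$ are always dependent. Thus any two of the lines $\langle\uu,M\uu\rangle$ in $\mathbb{P}^3(\C)$ meet. These lines do not lie in a plane, and so they pass through a common point $\ee$. Then $M\uu$ is proportional to $\uu$ modulo $\ee$ for every $\uu$, which forces $M-\lambda I$ to have image in $\C\ee$ for some $\lambda$. This contradicts Condition \ref{rk}, and the lemma is proved.

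\subsection{Definition of the good and bad pairs}
Fix a closed ball $\Omega$ on which $Q_1>0$. Let $\cU$ be the set of $\uu\in\Z^4\cap U\Omega$ for which $p_\uu=Q_1(\uu)$ is prime. Then $p_\uu\asymp U^2$, the matrices $\sigma_\uu$ are uniformly bounded, and $\#\cU\gg U^4/\log U$ by (\ref{one}). We call $\kappa=(\uu,\vv)\in\cU^2$ \emph{good} if
\[p_\uu\ne p_\vv,\qquad(\tau_0(\uu,\vv),p_\uu p_\vv)=1,\qquad F_\kappa\text{ is irreducible over }\Q,\]
and \emph{bad} otherwise. Let $\cK$ be the set of good pairs.

\begin{prop}\label{pairs}
There are $O(U^{15/2}\log U)$ bad pairs. Any one form occurs as $F_\kappa$ for $O(U^{7/2+\ep})$ good pairs.
\end{prop}

We need three counting results, each for integer points in a box of side $O(U)$.
\begin{enumerate}
\item A fixed polynomial, irreducible over $\Q(t_1,\ldots,t_n)$, has $O(U^{n-1/2}\log U)$ reducible specializations (Cohen \cite{Coh}).
\item There are $O(U^n/M+U^{n-1})$ points at which two fixed coprime polynomials in $n$ variables share a prime factor exceeding $M$ (Ekedahl's sieve, in the form of Bhargava \cite[Theorem 3.3]{Bha}).
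\item An irreducible affine variety of dimension $m$ and degree $d$ in $\mathbb{A}^n$ contains $O_{n,d,\ep}(U^{m-1+1/d+\ep})$ points (Pila \cite{Pil}).
\end{enumerate}
There are $O(U^6\log U)$ pairs with $p_\uu=p_\vv$. The first assertion therefore follows from Lemma \ref{generic} and the first two results.

For a good pair the denominator of $\tau\det A_2$ is $p_\uu^2p_\vv^2$. Thus $F_\kappa$ determines $\{p_\uu,p_\vv\}$, and there are $O(U^2\log U)$ choices for $\uu$. Given $\uu$, the vector $\vv$ lies on a quadric $Q_1(\vv)=p$, and $\tau(\uu,\vv)$ has a prescribed value different from $4$. The quadric contains a real multiple of $\uu$, at which $\tau=4$. Hence $\vv$ lies on a surface of bounded degree inside the quadric.

No component of this surface is a plane. Indeed, if $Q_1$ were constant on a plane $\vv_0+V$, then $V$ would be totally isotropic and $\vv_0\in V^\perp=V$, giving $Q_1(\vv_0)=0$. Pila's bound now leaves $O(U^{3/2+\ep})$ choices for $\vv$, as required.

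\section{Bounds for the generating functions}
For $\uu\in\cU$ the lattice $\cL_\uu=\{\x\in\Z^4:p_\uu\mid\x^TA_1\uu\}$ has index $p_\uu$ and is preserved by $\sigma_\uu$. For $\kappa=(\uu,\vv)\in\cK$ we put $\cL_\kappa=\cL_\uu\cap\cL_\vv$, which has index $I_\kappa=p_\uu p_\vv\asymp U^4$. We define
\[\theta_\kappa(\ual)=I_\kappa\sum_{\x\in\cL_\kappa}w(\sigma_\uu\x/B)w(\sigma_\vv\x/B)\,e\big(\alpha_1Q_2(\sigma_\uu\x)+\alpha_2Q_2(\sigma_\vv\x)\big)\]
and
\[\theta(\ual)=(\#\cU)^{-2}\sum_{\kappa\in\cK}\theta_\kappa(\ual).\]
These functions are periodic modulo $\Z^2$ and are $O(B^4)$. For $Z\ge1$ let $\mathfrak{M}(Z)$ be the set of $\ual\in[0,1]^2$ lying within $Z/N$ of a point $\ua/q$ with $q\le Z$, and let $\mathfrak{m}(Z)$ be its complement. The goal of this section is the following.

\begin{prop}\label{small}
For every measurable set $\cE\subseteq\mathfrak{m}(Z)$ we have
\[\int_\cE|\theta(\ual)|^2d\ual\ll HB^4\big(Z^{-1/2}+B^\ep\meas(\cE)^{1/2}\big).\]
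\end{prop}

It is enough to prove this for each $\theta_\kappa$.

\subsection{The quartic field}\label{field}
Choose a basis of $\cL_\kappa$ with entries at most $H$. In this basis the two forms occurring in $\theta_\kappa$ have integral Hessian matrices $E_1,E_2$, with entries at most $H$. Write $E(\ual)=\alpha_1E_1+\alpha_2E_2$ and
\[\Phi(\ual)=\det E(\ual)=I_\kappa^2\det(A_2)F_\kappa(\ual).\]
The resultant $\mathcal{R}$ of the two partial derivatives of $\Phi$ satisfies $1\le|\mathcal{R}|\le H$.

The integer matrix $\vartheta=\adj(E_1)E_2$ has irreducible characteristic polynomial, so that $K=\Q(\vartheta)$ is a quartic field. Every matrix $E(\ual)\vartheta^j$ is symmetric. Let $\ee$ be the first basis vector, and identify $h\in K$ with $\h=h\ee\in\Q^4$. Then
\[\h^TE_1\vv=\mathrm{Tr}_{K/\Q}(\delta hv)\]
for some $\delta\in K^*$. The conjugates of $h$ satisfy $|h^{(j)}|\le H|\h|$. If $d=|\det(\ee,\vartheta\ee,\vartheta^2\ee,\vartheta^3\ee)|$ then $1\le d\le H$, and $dh$ is an algebraic integer whenever $\h\in\Z^4$. Note that $E_1\h$ and $E_2\h$ are independent for all nonzero $\h\in\Q^4$.

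\begin{lemma}\label{bil}
For $X,V\ge1$ there are $O(H(XV)^{2+\ep})$ pairs of nonzero integer vectors with $|\h|\le X$, $|\vv|\le V$ and $\h^TE_1\vv=\h^TE_2\vv=0$.
\end{lemma}

The four integers $\h^TE_1\vartheta^j\vv$, for $0\le j\le3$, determine the nonzero product $hv$. The first two vanish and the others are $O(HXV)$. Given $hv$, the ideal $(dh)$ divides $(d^2hv)$, which leaves $O((HXV)^\ep)$ possibilities. Each ideal has $O(\log^3(2HXV))$ generators of the permitted size. Both bounds are uniform over quartic fields, the second because such a field has $O(1)$ units of bounded height. This proves the lemma.

Let $\cN(\ual)$ be the number of $(\h,\bxi)\in\Z^4\times\Z^4$ with
\[|\h|_\infty<B,\qquad|E(\ual)\h-\bxi|_\infty<1/B.\]
Weyl differencing and Poisson summation give
\[|\theta_\kappa(\ual)|^2\ll HB^4\sum_{|\h|\le HB}\sum_{\bxi\in\Z^4}\big(1+B|E(\ual)\h-\bxi|/H\big)^{-5}.\]
By taking differences, at most $\cN(\ual)$ pairs have $\h$ in a given half-open cube of side $B$ and $E(\ual)\h-\bxi$ in one of side $1/B$. Hence
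\begin{equation}\label{theta}
|\theta_\kappa(\ual)|^2\ll HB^4\cN(\ual).
\end{equation}
We call $(\h,\bxi)$ \emph{rational} if $\h\ne\mathbf{0}$ and $\bxi=E(\ub)\h$ for some $\ub\in\Q^2$. Let $\cN_0(\ual)$ be the number of rational pairs counted by $\cN(\ual)$.

\subsection{The rational pairs}
\begin{lemma}\label{rat}
We have $\int_{\mathfrak{m}(Z)}\cN_0(\ual)d\ual\ll HZ^{-1/2}$.
\end{lemma}

Write $\ub=\ua/q$ with $(a_1,a_2,q)=1$, and put $\ual=\ub+\ube$. By periodicity the integral is at most
\begin{equation}\label{unfold}
\sum_q\sum_{\substack{\ua\bmod q\\(\ua,q)=1}}\int n(\ua,q,\ube)\,d\ube,
\end{equation}
taken over the range in which $q>Z$ or $|\ube|>Z/N$. Here $n(\ua,q,\ube)$ counts the nonzero $\h$ in the lattice
\[\Gamma=\{\h\in\Z^4:q\mid E(\ua)\h\}\]
for which $|\h|_\infty<B$ and $|E(\ube)\h|_\infty<1/B$.

Put $\beta^{(j)}=\beta_1+\beta_2\vartheta^{(j)}/\det E_1$. The two inequalities confine $h$ to the box
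\[|h^{(j)}|\le H\min\big(B,(B|\beta^{(j)}|)^{-1}\big)\qquad(1\le j\le4).\]
The conjugates of $\vartheta$ differ by at least $1/H$, so that three of the $|\beta^{(j)}|$ are at least $|\ube|/H$. The product $V$ of the four bounds is therefore $O(HB^4(1+N|\ube|)^{-3})$.

The lattice $\Gamma$ is stable under $\vartheta$. Hence every nonzero $\h\in\Gamma$ satisfies
\[d\,|N_{K/\Q}(h)|=|\det(\h,\vartheta\h,\vartheta^2\h,\vartheta^3\h)|\ge[\Z^4:\Gamma].\]
If $dV<[\Z^4:\Gamma]$ the box contains no nonzero point of $\Gamma$. Otherwise it can be cut into $O(dV/[\Z^4:\Gamma])$ pieces, each containing at most one point. In either case
\begin{equation}\label{nbd}
n(\ua,q,\ube)\ll HB^4[\Z^4:\Gamma]^{-1}(1+N|\ube|)^{-3}.
\end{equation}

Let $d_1\mid d_2\mid d_3\mid d_4$ be the elementary divisors of $E(\ua)$, so that $[\Z^4:\Gamma]=q^4/\prod_i(d_i,q)$. The partial derivatives of $\Phi$ at $\ua$ are integer combinations of the $3\times3$ minors of $E(\ua)$, and so are divisible by $d_3$. Since $(\ua,q)=1$ we deduce that $(d_3,q)\mid\mathcal{R}$. Thus $[\Z^4:\Gamma]^{-1}\le Hq^{-4}(\Phi(\ua),q)$.

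By Huxley \cite{Hux}, a quartic polynomial of discriminant $D_0\ne0$ has at most $4|D_0|_p^{-1/2}$ roots modulo any power of $p$. Hence there are $O(Hm^{1+\ep})$ classes $\ua$ modulo $m$ with $(\ua,m)=1$ and $m\mid\Phi(\ua)$. It follows that
\[\sum_{\substack{\ua\bmod q\\(\ua,q)=1}}[\Z^4:\Gamma]^{-1}\ll Hq^{-4}\sum_{m\mid q}m\,(q/m)^2m^{1+\ep}\ll Hq^{-2+2\ep}.\]
Inserting this and (\ref{nbd}) into (\ref{unfold}) gives $O(HZ^{-1+2\ep})$, which proves the lemma.

\subsection{The remaining pairs}
\begin{lemma}\label{irr}
For $\lambda\ge1$, the set of $\ual\in[0,1]^2$ with $\cN(\ual)-\cN_0(\ual)\ge\lambda$ has measure $O(HB^\ep\lambda^{-2})$.
\end{lemma}

We may assume that $\lambda$ exceeds a large power of $U$. Davenport's shrinking lemma \cite[Lemma 12.6]{Dav} states that if both bounds in the definition of $\cN(\ual)$ are multiplied by $\eta\le1$, then $\gg\eta^4\cN(\ual)$ solutions remain. Taking $\eta$ to be a large constant times $\lambda^{-1/4}$, we obtain a pair with
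\begin{equation}\label{short}
0<|\h|\ll\eta B,\qquad|E(\ual)\h-\bxi|\ll\eta/B.
\end{equation}

We claim that this pair is not rational. Let $(\h',\bxi')$ be any pair counted by $\cN(\ual)$. Since $E(\ual)\vartheta^j$ is symmetric, the integers
\[(\vartheta^j\h)\cdot\bxi'-(\vartheta^j\h')\cdot\bxi\qquad(0\le j\le3)\]
are $O(H\eta)$, and therefore vanish. If $\bxi=E(\ub)\h$ it follows that $\bxi'-E(\ub)\h'$ is orthogonal to all the $\vartheta^j\h$, and so is zero. We would then have $\cN(\ual)-\cN_0(\ual)=1$, a contradiction.

Now let $\pi=E_1\h\wedge E_2\h$, and let $m$ be the highest common factor of its coordinates. Then $\vv=m^{-1}\pi\wedge\bxi$ may be viewed as a nonzero vector in $\Z^4$, orthogonal to $E_1\h$ and $E_2\h$. By (\ref{short}) we have
\[m|\vv|\ll|\pi|\eta/B\ll H\eta^3B.\]
Given $\h$ and $\vv$, there are at most $m$ choices for $\bxi$ modulo $\Z E_1\h+\Z E_2\h$. Each choice confines $\ual$, modulo $\Z^2$, to a set of measure $O((\eta/B)^2/|\pi|)$. Thus $(\h,\vv)$ accounts for measure $O((\eta/B)^3/|\vv|)$. Applying Lemma \ref{bil} in dyadic ranges of $|\vv|$, we obtain a total
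\[\ll HB^\ep(\eta/B)^3(\eta B)^2\,\eta^3B=HB^\ep\eta^8.\]
This proves the lemma.

Lemma \ref{irr} shows that the integral of $\cN-\cN_0$ over $\cE$ is $O(\lambda\meas(\cE)+HB^\ep/\lambda)$ for any $\lambda\ge1$. Taking $\lambda=\meas(\cE)^{-1/2}$, we deduce Proposition \ref{small} from (\ref{theta}) and Lemma \ref{rat}.

\section{Exponential sums: the Kloosterman refinement}\label{kloos}
We now establish the near-orthogonality of the $\theta_\kappa$.

\begin{prop}\label{large}
There is a set $\cE\subseteq[0,1]^2$ of measure $O(B^{-1/40})$ such that
\[\int_{[0,1]^2\setminus\cE}|\theta(\ual)|^2d\ual\ll B^4\big(U^{-1/3}+HB^{-1/60}\big).\]
\end{prop}

\subsection{The overlapping arcs}
Set
\[X=B^{4/3+1/100},\qquad R=B^{1/10},\qquad L=X/R.\]
Let $\cQ$ be the set of products $q=\ell r$ of primes $\ell\in[L,2L]$ and $r\in[R,2R]$. For $q\in\cQ$, or for a prime factor $q$ of such a modulus, let $\cA_q$ consist of the classes $\ua$ modulo $q$ for which $\Phi_\kappa(\ua)$ is coprime to $q$ for all $\kappa\in\cK$. This excludes a proportion $O(H/R)$ of the classes.

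Fix a smooth function $\varphi\ge0$ on $\R^2$, supported in the unit disc and of integral 1. Define
\[\chi_0(\ual)=N^2\Big(\sum_{q\in\cQ}q^2\Big)^{-1}\sum_{q\in\cQ}\sum_{\ua\in\Z^2}\varphi\big(N(\ual-\ua/q)\big),\]
and let $\chi$ be the same sum restricted to $\ua\in\cA_q$. The Fourier coefficient of $\chi_0$ at $\underline{y}\in\Z^2$ is $\hat\varphi(\underline{y}/N)\sum_{q\mid\underline{y}}q^2/\sum_qq^2$. By Parseval's identity,
\[\int_{[0,1]^2}|\chi_0-1|^2\ll(\#\cQ)^{-2}\sum_{q,q'\in\cQ}\frac{N^2}{[q,q']^2}\ll\frac{N^2}{X^2\#\cQ}\ll B^{-3/100}\log^2B.\]
Moreover $\chi_0-\chi$ is non-negative, with integral $O(H/R)$. Hence the set $\cE=\{\chi<1/2\}$ has measure $O(B^{-1/40})$. By positivity,
\[\int_{[0,1]^2\setminus\cE}|\theta|^2\le2\int_{[0,1]^2}|\theta|^2\chi\ll\sup_{|\ube|\le1/N}\E_{q\in\cQ}\,q^{-2}\sum_{\ua\in\cA_q}|\theta(\ua/q+\ube)|^2.\]
We will prove the following bound.

\begin{lemma}\label{orth}
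Uniformly for $\kappa,\kappa'\in\cK$ and $|\ube|\le1/N$, we have
\[\E_{q\in\cQ}\,q^{-2}\sum_{\ua\in\cA_q}\theta_\kappa(\ua/q+\ube)\overline{\theta_{\kappa'}(\ua/q+\ube)}\ll U^4B^4\mathbf{1}_{F_\kappa=F_{\kappa'}}+HB^{4-1/60}.\]
\end{lemma}

By Proposition \ref{pairs}, the first term contributes $O(U^{15/2+\ep}(\#\cU)^{-2}B^4)$ to the mean square of $\theta$, and this is $O(U^{-1/3}B^4)$. Thus Lemma \ref{orth} implies Proposition \ref{large}.

\subsection{The complete sums}
We absorb the factor involving $\ube$ into the weight, setting
\[W(\x)=w(\sigma_\uu\x)w(\sigma_\vv\x)\,e\big(N\beta_1Q_2(\sigma_\uu\x)+N\beta_2Q_2(\sigma_\vv\x)\big).\]
The support and the derivatives of $W$ are bounded independently of $U$ and $B$. We apply Poisson summation on $\cL_\kappa$ modulo $q$ and evaluate the Gauss sum in four variables. For $\ua\in\cA_q$ this gives
\[\theta_\kappa(\ua/q+\ube)=\frac{B^4}{q^2}\Big(\frac{\Phi(\ua)}{q}\Big)\sum_{\cc\in\Z^4}V(B\cc/q)\,e_q(-\Psi_\cc(\ua)),\]
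where $\Psi_\cc(\ua)=\frac12\cc^TE(\ua)^{-1}\cc$ is interpreted modulo $q$. Here $V$ is $\hat W$, written in the basis dual to our basis of $\cL_\kappa$. The dual lattice is a union of $I_\kappa$ translates of the standard lattice, whence
\begin{equation}\label{V2}
\sum_\cc|V(B\cc/q)|^2\ll U^4(q/B)^4.
\end{equation}

We mark objects belonging to $\kappa'$ with a dash. The expression in Lemma \ref{orth} is then
\begin{equation}\label{dual}
B^8\,\E_{q\in\cQ}\,q^{-6}\sum_{\cc,\cc'}V(B\cc/q)\overline{V'(B\cc'/q)}\,T_q(\cc,\cc'),
\end{equation}
with
\[T_q(\cc,\cc')=\sum_{\ua\in\cA_q}\Big(\frac{\Phi(\ua)\Phi'(\ua)}{q}\Big)e_q\big(\Psi'_{\cc'}(\ua)-\Psi_\cc(\ua)\big).\]
The phase is homogeneous of degree $-1$ in $\ua$, while the Jacobi symbol and the set $\cA_q$ are invariant under scaling. Hence $T_{\ell r}=T_\ell T_r$, with no twisting.

Let $G_{\cc,\cc'}=2\Phi\Phi'(\Psi'_{\cc'}-\Psi_\cc)$. This is a binary form of degree 7, with integer coefficients of size $O(H(|\cc|+|\cc'|)^2)$. For a prime $p$, the sum over the nonzero multiples of $\ua$ in $T_p$ is $\pm(p-1)$ if $p\mid G_{\cc,\cc'}(\ua)$, and is $\pm1$ otherwise. Therefore
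\begin{equation}\label{Tp}
|T_p(\cc,\cc')|\le9p\quad\text{unless }G_{\cc,\cc'}\text{ vanishes identically modulo }p.
\end{equation}

\begin{lemma}\label{means}
For a prime $r\in[R,2R]$, the mean of $T_r$ over $(\cc,\cc')\in\F_r^8$ is $O(1)$, and the mean of $|T_r|^2$ is $O(r^2)$.
\end{lemma}

For each $\ua\in\cA_r$ the phase is a nondegenerate quadratic form in $(\cc,\cc')$, so that the exponential has mean of modulus $r^{-4}$. This gives the first claim. For the second, fix two non-proportional vectors in $\cA_r$. The corresponding quadratic forms are irreducible. They are not proportional, since otherwise $E_1$ and $E_2$ would be proportional modulo $r$, whereas $r\nmid\mathcal{R}$. They therefore have $O(r^6)$ common zeros. Thus (\ref{Tp}) applies apart from a proportion $O(r^{-2})$ of the $(\cc,\cc')$, and for these we use the trivial bound $r^2$. The lemma follows.

\subsection{Proof of Lemma \ref{orth}}
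We first consider the terms of (\ref{dual}) for which $G_{\cc,\cc'}$ is the zero polynomial. Writing $\cc=E_1\h$, in the notation of Section \ref{field} we have
\[2\Psi_\cc(\ua)=\sum_{j=1}^4\frac{(\delta h^2)^{(j)}}{a_1+a_2\vartheta^{(j)}/\det E_1}.\]
If $\cc\ne\mathbf{0}$ this has a pole at every root of $F_\kappa$. Moreover it determines $\cc$ up to sign. If $F_\kappa\ne F_{\kappa'}$ the two forms are coprime, so that $\Psi_\cc=\Psi'_{\cc'}$ only for $\cc=\cc'=\mathbf{0}$. This term contributes $O(B^8X^{-4})=O(B^3)$. If $F_\kappa=F_{\kappa'}$, then each of $\cc,\cc'$ determines the other up to sign. By (\ref{V2}), Cauchy's inequality and the bound $|T_q|\le q^2$, the contribution is then $O(U^4B^4)$.

We turn to the terms with $G_{\cc,\cc'}\ne0$. Put $Y=X/B$. By the rapid decay of $\hat W$ we may discard those for which $|\cc|$ or $|\cc'|$ exceeds $B^{1/2}$. For the others the coefficients of $G_{\cc,\cc'}$ are $O(HB)$, and hence are smaller than $\ell$. Thus $T_\ell\ll L$ by (\ref{Tp}). Writing $\y=(\cc,\cc')$, we see that these terms contribute
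\[\ll B^8LX^{-6}\max_\ell\sum_{\y\in\Z^8}\big|\E_r\,V_r(\y/Y)T_r(\y)\big|,\]
where $V_r(\y/Y)=(X/q)^6V(B\cc/q)\overline{V'(B\cc'/q)}$ with $q=\ell r$. Any fixed Schwartz seminorm of $V_r$ is at most $H$.

By Cauchy's inequality, the square of the sum over $\y$ is
\[\ll Y^8\,\E_{r,r'}\sum_{\y\in\Z^8}(1+|\y/Y|^2)^5V_r(\y/Y)\overline{V_{r'}(\y/Y)}\,T_r(\y)\overline{T_{r'}(\y)}.\]
The function $T_r\overline{T_{r'}}$ has period $rr'\ll B^{1/5}$, while $Y\ge B^{1/3}$. Poisson summation therefore allows us to replace it by its mean, with an error $O(HY^8)$ in the inner sum. By Lemma \ref{means} this mean is $O(1)$ for $r\ne r'$, and $O(R^2)$ for $r=r'$. The displayed expression is thus $O(HY^{16}R\log R)$. We conclude that the terms with $G_{\cc,\cc'}\ne0$ contribute
\[\ll HB^8LX^{-6}Y^8(R\log R)^{1/2}=HX^3R^{-1/2}(\log R)^{1/2}\ll HB^{4-1/60}.\]
This completes the proof of Lemma \ref{orth}.

\section{Proof of Theorem \ref{T3}}
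On dividing $Q_1$ by a suitable integer and adjusting $f$, we may assume that $Q_1$ is primitive and takes positive values.

\subsection{The average over reflections}
Suppose first that Condition \ref{rk} holds. Put $\Delta=\Delta(g)+B^{-1}$ and $U=\Delta^{-c_0}$, so that $U\le B^{c_0}$. We may assume that $U$ is large, since otherwise (\ref{Sdef}) is trivial. Define
\[\rho(\x)=\E_{\uu\in\cU}\,p_\uu\mathbf{1}_{\cL_\uu}(\x).\]

For $\uu,\vv\in\cU$ the lattice $\cL_\uu\cap\cL_\vv$ has index $p_\uu p_\vv$, unless $p_\uu=p_\vv=p$ and $\vv$ is a multiple of $\uu$ modulo $p$. In this exceptional case the index is $p$. The bivector $\uu\wedge\vv$ is then divisible by $p$ and of size $O(p)$. Since $\uu$ is primitive and $|\vv|\ll|\uu|$, there are $O(1)$ exceptional $\vv$ for each $\uu$. Expanding the square, we find that
\[\sum_{|\x|_\infty\le CB}(\rho(\x)-1)^2\ll B^4U^2(\#\cU)^{-1}+HB^3\ll B^4U^{-1}\]
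for any fixed $C$. We may therefore insert the factor $\rho(\x)$ into $S$ at a cost $O(B^4U^{-1/2})$. In the term belonging to $\uu$ we replace $\x$ by $\sigma_\uu\x$, obtaining
\[S=\sum_{|\x|\ll B}f(Q_1(\x))\,\E_\uu\,p_\uu\mathbf{1}_{\cL_\uu}(\x)w(\sigma_\uu\x/B)g(Q_2(\sigma_\uu\x))+O(B^4U^{-1/2}).\]
Cauchy's inequality now gives $|S|^2\ll B^4\,\E_{\uu,\vv}S_{\uu,\vv}+B^8U^{-1}$, where
\[S_{\uu,\vv}=p_\uu p_\vv\sum_{\x\in\cL_\uu\cap\cL_\vv}w(\sigma_\uu\x/B)w(\sigma_\vv\x/B)g(Q_2(\sigma_\uu\x))\overline{g(Q_2(\sigma_\vv\x))}.\]

We have $S_{\uu,\vv}\ll U^2B^4$ for the exceptional pairs, and $S_{\uu,\vv}\ll B^4$ for all others. By Proposition \ref{pairs} the bad pairs therefore contribute $O(B^4U^{-1/3})$ to the average. For the good pairs we use Fourier inversion, which yields
\begin{equation}\label{amp}
|S|^2\ll B^8U^{-1/3}+B^4\int_{[0,1]^2}|\hat g(\alpha_1)\hat g(-\alpha_2)\theta(\ual)|\,d\ual.
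\end{equation}

The major arcs $\mathfrak{M}(Z)$ have measure $O(Z^5N^{-2})$, and so contribute $O(Z^5\Delta^2B^4)$ to the integral. On the minor arcs we apply Proposition \ref{large} outside its exceptional set, and Proposition \ref{small} inside. This gives
\[\int_{\mathfrak{m}(Z)}|\theta|^2\ll B^4\big(U^{-1/3}+HZ^{-1/2}+HB^{-1/100}\big).\]
We take $Z$ to be a sufficiently large fixed power of $U$. If $c_0$ is small enough, the last bound is $O(B^4U^{-1/3})$, and also $Z^5\Delta^2\le U^{-1}$. Since $\int_0^1|\hat g|^2\ll N$, Cauchy's inequality shows that the integral in (\ref{amp}) is $O(B^4U^{-1/6})$. Hence $S\ll B^4U^{-1/12}$, as required.

\subsection{Pencils containing a form of rank one}
Suppose now that $A_2-\lambda A_1$ has rank one. Then $\lambda$ is a root of multiplicity at least 3 of a rational quartic, and so is rational. It is nonzero since $\det A_2\ne0$. Replacing $Q_2$ by a multiple $dQ_2$, and $g(n)$ by $g(n/d)\mathbf{1}_{d\mid n}$, leaves $S$ and $\Delta(g)$ unchanged. After a unimodular substitution we may therefore assume that $Q_2=\lambda Q_1+\mu x_1^2$ with nonzero integers $\lambda,\mu$. We may also suppose that $f$ is supported on $|n|\ll N$. Then
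\[S=\sum_{|t|\ll B}\sum_nf(n)g(\lambda n+\mu t^2)\int_0^1S_t(\alpha)e(-\alpha n)d\alpha,\]
where
\[S_t(\alpha)=\sum_{\substack{\x\in\Z^4\\x_1=t}}w(\x/B)e(\alpha Q_1(\x)).\]

In $\sum_t|S_t(\alpha)|^2$ we difference by vectors $\h$ with $h_1=0$. Such a vector is determined by three suitable coordinates of $A_1\h$. Poisson summation and (\ref{lin}) therefore give $\sum_t|S_t(\alpha)|^2\ll B^7\omega(\alpha)^{-3}$. The integral of this over $\omega(\alpha)>Z$ is $O(B^5/Z)$. By the inequalities of Cauchy and Bessel, this range of $\alpha$ contributes $O(B^4Z^{-1/2})$ to $S$.

The set on which $\omega(\alpha)\le Z$ has measure $O(Z^2/N)$. For each $\alpha$ in it the integrand, summed over $t$ and $n$, equals
\[\int_0^1\hat g(\beta)\hat f(\alpha-\lambda\beta)\sum_\x w(\x/B)e\big(\alpha Q_1(\x)+\beta\mu x_1^2\big)\,d\beta.\]
Applying (\ref{weyl}) in the variable $x_1$, we bound the inner sum by $B^4\omega(a\alpha+\mu\beta)^{-1/2}$, where $a$ is the coefficient of $x_1^2$ in $Q_1$. We have
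\[\|\hat g\|_3\ll N^{2/3}\Delta(g)^{1/3},\qquad\|\hat f\|_2\ll N^{1/2},\qquad\|\omega^{-1/2}\|_6\ll N^{-1/6},\]
the last by (\ref{mom}). H\"older's inequality now shows that
\[S\ll B^4\big(Z^{-1/2}+Z^2\Delta(g)^{1/3}\big).\]
The choice $Z=(\Delta(g)+B^{-1})^{-1/10}$ completes the proof of Theorem \ref{T3}.

\section{Proof of Theorems \ref{T2} and \ref{T1}}
We begin with Theorem \ref{T2}. Write
\[\Lambda(Q_1)\Lambda(Q_2)-\Lambda^\sharp(Q_1)\Lambda^\sharp(Q_2)=\Lambda(Q_1)(\Lambda-\Lambda^\sharp)(Q_2)+(\Lambda-\Lambda^\sharp)(Q_1)\Lambda^\sharp(Q_2).\]
All the functions here are $O(\log N)$. The hypotheses of Theorem \ref{T3} are symmetric in the two forms, so that it applies to each term on the right. By Lemma \ref{model} we may thus replace $\Lambda$ by $\Lambda^\sharp$ in both places, with an error $O(B^4(\log B)^{-A})$.

Let $\gamma(d)$ be the proportion of $\x$ modulo $d$ for which $d\mid Q_1(\x)Q_2(\x)$. For large $p$ each form has $p^3+O(p^2)$ zeros modulo $p$, and there are $O(p^2)$ common zeros. Hence $\gamma(p)=2/p+O(p^{-2})$, and the factors of $\mathfrak{S}$ are $1+O(p^{-2})$. If some $\gamma(p)=1$, then both $\mathfrak{S}$ and the sum with $\Lambda^\sharp$ vanish. Otherwise we apply (\ref{FL}), noting that
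\[\sum_{d\mid Q_1(\x)Q_2(\x)}w(\x/B)=\gamma(d)B^4\int w+O(d^4B^3).\]
This produces the stated main term with $\mathfrak{S}$ truncated to $p<z$. The omitted factors have product $1+O(1/z)$, and Theorem \ref{T2} follows.

\medskip
We turn to Theorem \ref{T1}. Condition \ref{local} implies that the two distinct forms are not proportional. Let their ranks be $r_1\le r_2$, so that $r_1\ge2$. Take an integer point $\ba$ at which both forms are positive. By the Chinese Remainder Theorem there is a residue class of vectors $\bb$ for which $Q_1(\bb)Q_2(\bb)$ is coprime to $Q_1(\ba)Q_2(\ba)$. Any lattice containing $\ba$ and $\bb$ inherits Condition \ref{local}. We may choose $(\ba,\bb)$ outside any given proper Zariski closed set.

We shall use the following consequence of Hecke's prime ideal theorem \cite{Hec}. Let $q$ be a primitive irreducible binary quadratic form, positive on a closed disc $\Omega$, and let $(q(\y_0),M)=1$. Then, for large $B$, there are $\gg B^2/\log B$ points $\y\in B\Omega$ with $\y\equiv\y_0\pmod M$ at which $q(\y)$ is prime. There are now three cases, which exhaust the hypotheses of the theorem.

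\medskip\noindent\emph{Case 1: $r_1\ge4$.} For generic $\ba,\bb$ and two further generic integer vectors, the restrictions of the forms to the lattice they span are non-proportional and have nonzero determinant. Theorem \ref{T2} then gives the result.

\medskip\noindent\emph{Case 2: $r_1=r_2=2$ and $k_0=4$.} Each $Q_j$ is an irreducible binary form on the quotient of $\Z^k$ by its kernel. The image of $\Z^k$ in the product of these quotients has finite index, and so contains all multiples of some integer $M$. Choose a point at which $Q_1Q_2$ is coprime to $M$. We may then apply Hecke's theorem to the two binary forms independently, in the residue classes of this point.

\medskip\noindent\emph{Case 3: $r_1\le3\le r_2$ and $k_0>r_1$.} There is an integer vector $\ee$ with $A_1\ee=\mathbf{0}\ne A_2\ee$. For generic $\ba,\bb$ the form $Q_2$ is nondegenerate on the span of $\ba,\bb,\ee$. The discriminant $(\ba^TA_1\bb)^2-4Q_1(\ba)Q_1(\bb)$ is not a square in $\Q[\bb]$, since otherwise $Q_1$ would factor. By Hilbert's irreducibility theorem we may choose $\bb$ so that its value is not a square either, as in \cite[\S10]{HBP}. At the point $y_1\ba+y_2\bb+t\ee$ we then have
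\[Q_1=q(\y),\qquad Q_2=ct^2+l(\y)t+q'(\y).\]
Here $q$ is primitive and irreducible, and the ternary form has Hessian determinant $D_0\ne0$.

Let $M=2|D_0|\max(|c|,1)$, and choose $\y_0$ with $q(\y_0)q'(\y_0)$ coprime to $M$. For a small fixed $\eta>0$ let $\cY$ be the set of $\y\equiv\y_0\pmod M$ with $|\y-(B,0)|\le\eta B$ and $q(\y)$ prime. Then $\#\cY\gg B^2/\log B$.

For $\y\in\cY$ the polynomial $Q_2$ in $t$ has no fixed prime divisor. If $p\mid M$ this is seen on taking $t=0$. If $p\nmid M$ the polynomial is nonzero modulo $p$, because $\y$ is primitive and a nondegenerate ternary form cannot vanish on a plane. It therefore has at most $2<p$ roots. When $c=0$ we choose $\y\in\cY$ with $l(\y)\ne0$, and Dirichlet's theorem finishes the proof.

When $c\ne0$ we have $4cQ_2=s^2+m(\y)$, where $s=2ct+l(\y)$, and $m=4cq'-l^2$ is a binary form of nonzero determinant. Let $\mathcal{S}$ be the set of $s\equiv l(\y_0)\pmod{2c}$ with $|s-l(B,0)|\le\eta B$. For $\y\in\cY$ and $s\in\mathcal{S}$ the value of $t$ is an integer of size $O(\eta B)$, so that $Q_2\asymp N$ if $\eta$ is small enough. By (\ref{FL}),
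\begin{equation}\label{low}
\sum_{\y\in\cY}\sum_{s\in\mathcal{S}}\Lambda^\sharp(Q_2)\gg\#\cY\cdot B\prod_{2<p<z}\Big(1-\frac2p\Big)\gg B^3(\log B)^{-3}.
\end{equation}

Take $g$ as in Lemma \ref{model}, and put $J(n)=\sum_{s\in\mathcal{S}}g((s^2+n)/4c)$, where $g$ vanishes off the integers. The sixth moment of $\sum_{s\in\mathcal{S}}e(\beta s^2)$ counts solutions of a Diophantine equation, and so is $O(B^4)$ by (\ref{weyl}) and (\ref{mom}). Parseval's identity and H\"older's inequality give
\[\sum_n|J(n)|^2=\int_0^1|\hat g(4c\beta)|^2\Big|\sum_{s\in\mathcal{S}}e(\beta s^2)\Big|^2d\beta\ll\|\hat g\|_3^2B^{4/3}\ll B^4(\log B)^{-A}\]
for every fixed $A$. Again by (\ref{weyl}) and (\ref{mom}), the equation $m(\y)=m(\y')$ has $O(B^2\log B)$ solutions of size $O(B)$. Cauchy's inequality therefore yields
\[\sum_{\y\in\cY}|J(m(\y))|\ll B^3(\log B)^{-4}.\]
Hence (\ref{low}) remains true with $\Lambda$ in place of $\Lambda^\sharp$. Since proper prime powers are negligible, this completes the proof of Theorem \ref{T1}.

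\end{document}
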